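\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title[Classes of positive volume on complex fourfolds]{Classes of positive volume and K\"ahler metrics on compact complex fourfolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that, on an arbitrary compact complex fourfold, a $(1,1)$-class of positive volume is K\"ahler once it is K\"ahler near every proper analytic subset. This gives a criterion of Nakai--Moishezon type which does not presuppose a K\"ahler metric. We also prove the conjectures of Demailly--P\u aun and of Boucksom for all fourfolds with a pluriclosed metric.
\end{abstract}

\maketitle

\section{introduction}

By the solution of the Grauert--Riemenschneider conjecture, due to Siu \cite{Si2} and Demailly \cite{De1}, a compact complex manifold is Moishezon if it carries a semipositive line bundle whose curvature is positive somewhere. Singular metrics were later allowed by Ji--Shiffman \cite{JS} and Popovici \cite{Po1}. For transcendental classes there are two conjectures of this kind. Demailly and P\u aun \cite{DP} predicted that a nef class with positive top self-intersection contains a K\"ahler current. Boucksom \cite{Bo} conjectured that a K\"ahler current exists whenever there is a closed positive $(1,1)$-current whose absolutely continuous part has nonzero top power. In both cases the manifold would be bimeromorphic to a K\"ahler one \cite{DP}.

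The Hermitian Monge--Amp\`ere equation, solved by Tosatti and Weinkove \cite{TW}, has led to several special cases. Chiose \cite{Ch2} proved the first conjecture when there is a metric with $dd^c\omega=dd^c\omega^2=0$. For pluriclosed metrics, that is when only $dd^c\omega=0$, Nguyen \cite{Ng} treated semipositive classes, and nef classes on threefolds. Guedj--Lu \cite{GL} and Boucksom--Guedj--Lu \cite{BGL} worked under uniform bounds for Monge--Amp\`ere masses. Xia and Zhang \cite{XZ} have now shown that these masses can be unbounded, already in dimension three.

The difficulty is the one met by Ko\l odziej and Nguyen \cite{KN1,KN2} in their study of existence and stability of weak solutions. The comparison principle holds only up to a torsion error, and this error grows with the oscillation of the potentials. Here the potentials are unbounded and nothing is known about their singularities. We show that in dimension four the error can still be made to disappear, both on the manifold and on its square.

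\emph{Results.} Throughout, $X$ is a compact connected complex manifold of dimension $n$, $\omega$ is a Hermitian metric, and $\alpha$ is a smooth closed real $(1,1)$-form. Its class consists of the currents $\alpha+dd^cu$. We say that $\alpha$ has \emph{positive volume} if its class contains a current $T\geq0$ with $\int_XT_{ac}^n>0$. We say that $\alpha$ is \emph{K\"ahler near} a compact set $Z$ if $\alpha+dd^c\chi>0$ on a neighbourhood of $Z$ for some $\chi\in C^\infty(X)$.

\medskip
\noindent{\bf Theorem A.} {\em Let $n\leq4$. If $\alpha$ has positive volume and is K\"ahler near every proper analytic subset of $X$, then its class contains a K\"ahler metric.}
\medskip

Both conditions are necessary, and there is no hypothesis on $\omega$. In particular, Boucksom's conjecture holds for every fourfold without proper subvarieties of positive dimension. For nef classes the second condition can be tested numerically.

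\medskip
\noindent{\bf Theorem B.} {\em Let $n\leq4$, and let $\alpha$ be nef and of positive volume. If $\int_Z\alpha^{\dim Z}>0$ for every irreducible analytic set $Z\subsetneq X$ of positive dimension, then the class of $\alpha$ contains a K\"ahler metric.}
\medskip

In the criterion of \cite{DP} the manifold is assumed to be K\"ahler. Here this is part of the conclusion. On a pluriclosed fourfold no condition on subvarieties is needed, and both conjectures hold.

\medskip
\noindent{\bf Theorem C.} {\em Let $n=4$ and $dd^c\omega=0$. Suppose that $\alpha$ has positive volume, or that $\alpha$ is nef and $\int_X\alpha^4>0$. Then the class of $\alpha$ contains a K\"ahler current, and $X$ is K\"ahler.}
\medskip

These results fall short of the full conjectures. For fourfolds without a pluriclosed metric we do not remove the condition on subvarieties, and we do not show that a nef class with $\int_X\alpha^4>0$ has positive volume. For $n\geq5$ our method would need Lemma~\ref{sub} for higher powers, which we cannot prove.

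The proof of Theorem A starts from mass concentration along the diagonal of $X\times X$, an idea taken from \cite{DP}. The direct image argument used there needs a K\"ahler form. We replace it by a gluing procedure in the compact space of normalised $\alpha$-psh functions (Proposition~\ref{glue}), which works in every dimension. Our use of envelopes to estimate masses follows \cite{GL}. The combination of Lamari's lemma with Monge--Amp\`ere masses in Theorem C goes back to \cite{Ch2,Po2}; see also Tosatti's recent proof of the transcendental Morse inequality on K\"ahler manifolds \cite{To}.

\section{preliminaries}

Fix $A\geq1$ with $-A\omega\leq\alpha\leq A\omega$, and write $\omega_\psi=\omega+dd^c\psi$. Integration against the Gauduchon metric conformal to $\omega$ shows that
\begin{equation}\label{trace}
\int_X(\theta+dd^cu)\wedge\omega^{n-1}\leq C\int_X|\theta|\,\omega^n
\end{equation}
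whenever the integrand on the left is nonnegative. If $P$ is a product of $n-p$ semipositive $(1,1)$-forms, then $i^{p^2}\xi\wedge\bar\zeta\wedge P$ is a semipositive Hermitian form on $(p,0)$-forms. The Cauchy--Schwarz inequality will refer to this form.

We use the following known results.

\smallskip
\noindent(R1) \emph{Regularisation} \cite{De2}, \cite[Theorem 2.4]{Bo}. Let $T=\alpha+dd^cv\geq c\,\omega$. There are functions $v_m\to v$ in $L^1$, each smooth outside a proper analytic set along which it has logarithmic poles, such that $T_m=\alpha+dd^cv_m\geq(c-\varepsilon_m)\omega$, $\varepsilon_m\to0$, and $T_{m,ac}\to T_{ac}$ almost everywhere.

\smallskip
\noindent(R2) \emph{Envelopes} \cite{CZ,CM}. Let $\theta$ be a Hermitian metric and $g\in C^{1,1}(X)$. The largest $\theta$-psh function $h\leq g$ is $C^{1,1}$. Almost everywhere, $(\theta+dd^ch)^n=0$ on $\{h<g\}$ and $dd^ch=dd^cg$ on $\{h=g\}$. For smooth $g$ the same holds for the largest $h\leq g$ with $\theta+dd^ch$ in the closed G\aa rding cone $\overline\Gamma_k$ of $\omega$, the equation being $(\theta+dd^ch)^k\wedge\omega^{n-k}=0$.

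\smallskip
\noindent(R3) \emph{Duality} \cite{La}. Let $\beta$ be a smooth real $(1,1)$-form with $\int_X\beta\wedge G\geq0$ for every smooth, strictly positive, $dd^c$-closed $(n-1,n-1)$-form $G$. Then $\beta+dd^cu\geq0$ for some quasi-psh function $u$.

\smallskip
For $n\leq3$ the next lemma is a computation of Chiose \cite{Ch2}.

\begin{lemma}\label{nef}
Let $\alpha$ be nef with $\int_X\alpha^n>0$. If $n\leq3$, or if $n=4$ and $dd^c\omega=0$, then $\alpha$ has positive volume.
\end{lemma}

\begin{proof}
By \cite{TW} there is a smooth $\beta=\alpha+dd^cu$ such that $\theta=\beta+\varepsilon\omega>0$ and $\theta^n=c_\varepsilon\omega^n$. Expanding $\beta=\theta-\varepsilon\omega$ and using \eqref{trace}, we get $\int\beta^k\wedge\omega^{n-k}\geq-C$ for $k\leq2$. In the pluriclosed case we also have $\int\beta^3\wedge\omega=\int\alpha^3\wedge\omega$. Hence $\int\theta^n\geq\int\alpha^n-C\varepsilon$, so $c_\varepsilon\geq c>0$ for small $\varepsilon$.

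For every Hermitian metric $\sigma$ it follows that $\theta\wedge\sigma^{n-1}\geq(c\,\omega^n/\sigma^n)^{1/n}\sigma^n$. This inequality passes to a weak limit $T\geq0$ in the class of $\alpha$, and then to $T_{ac}$. Letting $\sigma$ run through a countable dense set gives $T_{ac}^n\geq c\,\omega^n$.
\end{proof}

The mass of $\omega_\psi^2$ on $\{\psi\geq-L\}$ is easily seen to be $O(L)$. We need slightly more.

\begin{lemma}\label{sub}
Let $n\geq3$. Given $\varepsilon>0$ and $L'\geq1$, there is $L''$ with the following property. If $\psi\leq0$ is $\omega$-psh, and is smooth outside an analytic set along which it tends to $-\infty$, then for some $L\in[L',L'']$
\[
\int_{\{\psi\geq-L\}}\omega_\psi^2\wedge\omega^{n-2}\leq\varepsilon L.
\]
\end{lemma}

\begin{proof}
Fix a smooth convex function $\kappa$ on $(-\infty,0]$, constant on $(-\infty,-2]$, with $0\leq\kappa'\leq1$ and with $\kappa',\kappa''\geq c>0$ on $[-1,0]$. For $\ell\geq1$ the function $u=\ell\kappa(\psi/\ell)$ is smooth and $\omega$-psh on $X$, and
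\begin{equation}\label{trunc}
\omega_u\geq c\,\omega_\psi+c\,\ell^{-1}d\psi\wedge d^c\psi\quad\text{on }\{\psi\geq-\ell\}.
\end{equation}
Thus \eqref{trace} gives $\int_{\{\psi\geq-\ell\}}|d\psi|^2\omega^n\leq C\ell$. It also gives $\int\omega_u^2\wedge\omega^{n-2}\leq C+|I_\ell|$, where $I_\ell=\int(dd^cu)^2\wedge\omega^{n-2}$. By the Stokes theorem,
\begin{equation}\label{I}
|I_\ell|=\Big|\int du\wedge d^cu\wedge dd^c\omega^{n-2}\Big|
=\Big|\int\kappa'(\psi/\ell)^2\,d^c\psi\wedge dd^c\psi\wedge d\omega^{n-2}\Big|.
\end{equation}
The first expression is at most $C\ell$. Squaring \eqref{trunc}, we deduce
\begin{equation}\label{energy}
\int_{\{\psi\geq-\ell\}}d\psi\wedge d^c\psi\wedge\omega_\psi\wedge\omega^{n-2}\leq C\ell^2.
\end{equation}

Let $Q$ be a large integer. For $L=L'(3Q)^j$, $1\leq j\leq Q$, the collars $\{-2L\leq\psi<-L/Q\}$ are disjoint. Choose $L$ so that its collar has $\omega_\psi\wedge\omega^{n-1}$-mass at most $C/Q$. In the second expression in \eqref{I} take $\ell=L$ and write $dd^c\psi=\omega_\psi-\omega$. The term containing $\omega$ is $O(\sqrt L)$. To the other term apply the Cauchy--Schwarz inequality and \eqref{energy}, separately on $\{\psi\geq-L/Q\}$ and on the collar. We obtain
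\[
|I_L|\leq C\big(\sqrt L+L/Q+L/\sqrt Q\big).
\]
Since $L\geq Q$, the statement follows from \eqref{trunc} when $Q$ is large.
\end{proof}

\section{comparison principle and mass estimates}\label{S3}

Let $Y$ be $X$ or $X\times X$, and let $N=\dim Y$. On the product, $\omega_1,\omega_2$ are the pull-backs of $\omega$, and $\beta\boxplus\beta$ is the sum of the two pull-backs of a form or function $\beta$. Put $\gamma=\omega_1+\omega_2$ on $X\times X$, and $\gamma=\omega_1=\omega$ on $X$.

Let $B=A+3$ and $0<\delta\leq1$. A \emph{weight} on $X$ is one of the forms $\delta\omega^a$, $2\leq a\leq n$. A weight on $X\times X$ is the pull-back of a weight from one factor, or the product of such pull-backs from both factors. For $\theta\geq0$ and $E\subset Y$ define
\[
e(\theta,E)=\sum_\Psi\int_E(\theta+\delta\gamma)^{N-|\Psi|}\wedge\Psi,
\]
where the sum is over all weights and $\Psi$ has bidegree $(|\Psi|,|\Psi|)$. It is essential that the exponent $a=1$ does not occur.

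\begin{proposition}[comparison principle]\label{comp}
Let $W\subset Y$ be open. Let $\theta_0,\theta_1\geq0$ be forms on $W$, each equal to a smooth closed form plus $B\delta\gamma$ plus $dd^c$ of a locally $C^{1,1}$ function. Suppose that $\theta_0=\theta_1+dd^c\rho$, where $\rho$ is locally $C^{1,1}$ and $\{\rho\geq0\}$ is compact in $W$. Then
\begin{align}
e(\theta_0,\{\rho\geq1\})&\leq C\,e(\theta_1,\{\rho>0\}),\label{ca}\\
\int_{\{\rho\geq1\}}\theta_0^N&\leq\int_{\{\rho>0\}}\theta_1^N+C\,e(\theta_1,\{\rho>0\}).\label{cb}
\end{align}
The constant depends only on $X,\omega,B$ and an upper bound for $\rho$.
\end{proposition}

\begin{proof}
Call $P$ admissible if it is a product of factors taken from $\theta_0,\theta_1,\delta\gamma$. We claim that, if $\Psi$ is a weight or $1$ and $P\wedge\Psi$ has bidegree $(N-1,N-1)$, then
\begin{equation}\label{torsion}
|dd^c(P\wedge\Psi)|\leq C\sum P'\wedge\Psi',
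\end{equation}
where the $\Psi'$ are weights and the $P'$ are admissible, with no more factors $\theta_0$ than $P$.

Indeed, the differential of each factor of $P$ is $\delta\,d\gamma$ or $B\delta\,d\gamma$. For a product $S$ of semipositive forms the Cauchy--Schwarz inequality gives
\[
|dd^c\omega_i\wedge S|\leq C\omega_i^2\wedge S,\qquad
|d\omega_i\wedge d^c\omega_j\wedge S|\leq C(\omega_i^2\wedge\omega_j+\omega_i\wedge\omega_j^2)\wedge S.
\]
So each term in the Leibniz expansion is bounded by terms obtained as follows. One or two factors of $P\wedge\Psi$ are marked. Each marked factor of $P$ is replaced by some $\delta\omega_i$. Then one of the marked forms $\omega_i$ is squared. The squared form now has exponent at least two, and it is accompanied by a factor $\delta$, coming from $P$ or from $\Psi$. If there is a second marked factor and it came from $P$, we bound it by $\delta\gamma$ and include it in $P'$. This proves \eqref{torsion}.

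Let $\chi_0$ be smooth and nondecreasing, equal to $0$ for $t\leq0$ and to $1$ for $t\geq1$. Put $\chi_{p+1}(t)=\int_0^t\chi_p$. Since
\[
\chi_p(\rho)\,dd^c\rho=dd^c\chi_{p+1}(\rho)-\chi_p'(\rho)\,d\rho\wedge d^c\rho,
\]
integration by parts gives
\begin{equation}\label{parts}
\int\chi_p(\rho)(\theta_0-\theta_1)\wedge P\wedge\Psi\leq\int\chi_{p+1}(\rho)\,dd^c(P\wedge\Psi).
\end{equation}
For $C^{1,1}$ potentials the Leibniz rule and the integration by parts are justified by mollification and bounded convergence.

By \eqref{torsion}, \eqref{parts} and induction on the number of factors $\theta_0$, we have $\int\chi_p(\rho)P\wedge\Psi\leq C_p\,e(\theta_1,\{\rho>0\})$ for every weight $\Psi$ and every admissible $P$ of complementary degree. This gives \eqref{ca}. Applying \eqref{parts} with $\Psi=1$ and $P=\theta_0^j\wedge\theta_1^{N-1-j}$, and summing over $j$, gives \eqref{cb}.
\end{proof}

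For the rest of this section $n\leq4$ and $\alpha$ has positive volume. Take $v_m$ from (R1) with $c=0$, normalised by $\sup v_m=0$. By Fatou's lemma, after passing to a subsequence, there are $c_0>0$ and $L_0\geq1$ such that
\[
\int_{\{v_m>-L_0\}}(T_m+\varepsilon_m\omega)^n\geq c_0\quad\text{for all }m.
\]
Suppose that $\varepsilon_m\leq\delta$, and from now on write $v=v_m$. Outside the poles of $v$ set
\[
\theta=\alpha+B\delta\omega+dd^cv,\qquad
\theta'=\theta+\delta\,dd^cv=(1+\delta)T_m-\delta\alpha+B\delta\omega.
\]
Both forms dominate $T_m+\varepsilon_m\omega+\delta\omega$. In particular,
\begin{equation}\label{mass}
\theta,\theta'\geq\delta\omega,\qquad\int_{\{v>-L_0\}}(\theta')^n\geq c_0.
\end{equation}

Given a constant $K\geq1$, put $U=\{\delta v>-K\}$. There is a sequence of pairs $(\delta,m)$ with $\varepsilon_m\leq\delta\to0$ along which
\begin{equation}\label{small}
e(\theta,U)\to0.
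\end{equation}
To see this, note that $\psi=v/(A+1)$ is $\omega$-psh and $\theta+\delta\omega\leq C(\omega_\psi+\omega)$. For $n\leq3$, \eqref{trace} gives $e(\theta,U)\leq C\delta$. For $n=4$ the only further term is bounded by $C\delta\int_{\{\psi\geq-K/\delta\}}\omega_\psi^2\wedge\omega^2$. Given $\varepsilon$ and $L'$, first choose $m$ with $\varepsilon_m\leq K/L''$. Then take $L$ from Lemma~\ref{sub} and put $\delta=K/L$. The term is at most $CK\varepsilon$, which proves \eqref{small}.

Below, $o(1)$ refers to this sequence. Each argument involves finitely many constants that are independent of $\delta,m,K$. We always take $K$ large in terms of them, so that the sets on which we integrate are relatively compact in $U$ or $U\times U$.

Finally, we extend $\theta|_U$ to a Hermitian metric $\hat\theta=\zeta\theta+(1-\zeta)\omega$ on $X$, where the cut-off function $\zeta$ equals $1$ on $U$ and vanishes near the poles. By \eqref{trace}, its mass is bounded independently of $\delta$ and $m$. For $b\geq0$ fix a smooth nondecreasing function $\vartheta_b\leq\min(t,b+1)$, with $\vartheta_b(t)=t$ for $t\leq b$, which is constant for large $t$.

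\begin{lemma}\label{one}
Let $\varphi$ be smooth with $-\Lambda\leq\varphi\leq0$, and let $b\geq0$. Let $h$ be the $\hat\theta$-psh envelope of $\vartheta_{b+3}(\varphi-v)$. Put
\[
\theta_h=\hat\theta+dd^ch,\qquad R_t=\{h-\delta v\leq t\},\qquad E=R_{b+2}\cap\{v+h=\varphi\}.
\]
Then $-\Lambda\leq h\leq\min(\varphi-v,b+4)$, and $\theta_h=\alpha+B\delta\omega+dd^c\varphi$ almost everywhere on $E$. Moreover,
\[
e(\theta_h,R_{b+2})=o(1),\qquad\int_{R_b}(\theta_h+\theta')^n\leq2^n\int_E\theta_h^n+o(1).
\]
\end{lemma}

\begin{proof}
The constant $-\Lambda$ is a competitor for the envelope, which gives the bounds for $h$. On $R_{b+2}$ we have $\delta v\geq-(b+2+\Lambda)$ and $h<b+3$. So near a contact point in this set the obstacle equals $\varphi-v$. By (R2), the restriction of $\theta_h^n$ to $R_{b+2}$ is carried by $E$, where $\theta_h$ has the stated form.

Put $\theta_0=(\theta_h+\theta')/2$. Apply \eqref{ca} with $\theta_1=\theta$ and $\rho=(h+\delta v+b)/2+\Lambda+2$. This function is bounded above, it is at least $1$ on $R_{b+2}$, and $\delta v$ is bounded below on $\{\rho\geq0\}$. Since $\theta_h\leq2\theta_0$, the first estimate follows from \eqref{small}.

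For the second, apply \eqref{cb} with the same $\theta_0$, with $\theta_1=\theta_h$ and with $\rho=(\delta v-h+b)/2+1$. Here $\{\rho\geq1\}=R_b$ and $\{\rho\geq0\}=R_{b+2}$.
\end{proof}

\section{the K\"ahler criterion}

Let $s$ be the section defining the exceptional divisor of the blow-up of $X\times X$ along the diagonal. Choose a metric on its line bundle such that $\psi=\log|s|^2\leq0$. As a function on $X\times X$, $\psi$ equals $\log\operatorname{dist}(x,y)^2$ up to a bounded term.

\begin{proposition}\label{diag}
If $n\leq4$ and $\alpha$ has positive volume, then there are $\nu>0$ and an $(\alpha\boxplus\alpha)$-psh function $\Phi\not\equiv-\infty$ on $X\times X$ with $\Phi\leq\nu\psi$.
\end{proposition}

\begin{proof}
\emph{Step 1. An obstacle with little mass near the diagonal.}
For $\ell\geq1$ take a smooth convex function $\chi$, constant for $t\leq-\ell-2$ and equal to $t$ for $t\geq-\ell$. For $0<\nu\leq1$ the function $g=\nu\chi(\psi)$ is smooth on $X\times X$. If $\tilde\omega$ is a Hermitian metric on the blow-up, then
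\[
\beta:=\alpha\boxplus\alpha+B\delta\gamma+dd^cg\leq C(\gamma+\nu\tilde\omega)+\nu\chi''(\psi)\,d\psi\wedge d^c\psi.
\]
The form $\chi''(\psi)\,d\psi\wedge d^c\psi$ has rank at most one. It is dominated by $C\tilde\omega+dd^c\chi(\psi)$, so by \eqref{trace} its mass is bounded independently of $\ell$. We can therefore fix $r$ large and $\nu$ small so that, for all $\ell$ and $\delta$,
\begin{equation}\label{well}
\int_{\{\psi<-r,\ \beta\geq0\}}\beta^{2n}\leq C\int_{\{\psi<-r\}}\gamma^{2n}+C\nu\leq\frac{c_0^2}{2}.
\end{equation}

\emph{Step 2. An envelope on the product.}
Fix $\ell$, and choose $\Lambda$ with $-\Lambda\leq g\leq0$. Set
\[
a=4L_0+1,\qquad b=2a+2\Lambda+4.
\]
Apply Lemma~\ref{one} with $\varphi=0$ and this $b$. We obtain a function $h$ with $0\leq h\leq\min(-v,b+4)$. Since $\theta'\geq\delta\omega$,
\[
\int_{R_b}(\theta_h+\delta\omega)^n\leq C,\qquad e(\theta_h,R_b)=o(1).
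\]
By Fubini's theorem and the definition of weights,
\begin{equation}\label{prod}
e(\theta_h\boxplus\theta_h,R_b\times R_b)=o(1).
\end{equation}

Put $V=v\boxplus v$ and $H=h\boxplus h$. Let $F$ be the $(\hat\theta\boxplus\hat\theta)$-psh envelope of the $C^{1,1}$ function $H+\vartheta_{a+1}(g-V-H)$, and let $\Theta=\hat\theta\boxplus\hat\theta+dd^cF$. As $V+H\leq0$, the function $H-\Lambda$ is a competitor. Hence
\begin{equation}\label{F}
-\Lambda\leq F-H\leq a+2,\qquad V+F\leq g.
\end{equation}

Consider $\rho=\delta V-F+a$ and $D=\{\rho\geq0\}$. On $D$ we have
\begin{equation}\label{D}
H-\delta V\leq a+\Lambda,\qquad F-H\leq a.
\end{equation}
By the second inequality and (R2), the restriction of $\Theta^{2n}$ to $D$ is carried by $\{V+F=g\}$, and there $\Theta=\beta$ almost everywhere. On $\{v>-L_0\}\times\{v>-L_0\}$ we have $F\leq2L_0$, and hence $\rho\geq1$. So \eqref{cb}, with $\theta_0=\theta'\boxplus\theta'$ and $\theta_1=\Theta$, together with \eqref{mass} gives
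\begin{equation}\label{lower}
c_0^2\leq\int_D\Theta^{2n}+C\,e(\Theta,D).
\end{equation}

\emph{Step 3. The error term.}
Apply \eqref{ca} with
\[
\theta_0=\frac{\Theta+\theta'\boxplus\theta'}2,\qquad
\theta_1=\theta_h\boxplus\theta_h,\qquad
\rho'=\frac{F-H}2-\frac{H-\delta V}2+\Lambda+\frac a2+1.
\]
By \eqref{F} and \eqref{D}, the function $\rho'$ is bounded above and $\rho'\geq1$ on $D$. On $\{\rho'\geq0\}$ we have $H-\delta V\leq b$. Since $h-\delta v\geq0$, this set lies in $R_b\times R_b$. Thus \eqref{prod} implies $e(\Theta,D)=o(1)$.

Comparing \eqref{lower} with \eqref{well}, we find, for small $\delta$ in our sequence, a point $p\in D$ with $\psi(p)\geq-r$ and
\[
(V+F)(p)=g(p)\geq-\nu r.
\]

\emph{Step 4. Passing to the limit.}
Define
\[
\Phi_{\ell,\delta}=V+\max\Big\{F+\frac{\delta V}{a+\Lambda},\,-\Lambda\Big\}.
\]
The function $F$ is bounded above independently of $\delta,m,K$. So for large $K$ the maximum equals $-\Lambda$ outside a compact subset of $U\times U$. It follows that $\Phi_{\ell,\delta}$ is $(\alpha\boxplus\alpha+C\delta\gamma)$-psh on all of $X\times X$. Also $\Phi_{\ell,\delta}\leq g\leq\nu\max(\psi,-\ell)$, and $\Phi_{\ell,\delta}(p)\geq-\nu r-1$ by \eqref{D}.

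This lower bound for the supremum does not depend on $\ell$ or $\delta$. By compactness of quasi-psh functions we may take $L^1$ limits along subsequences, first as $\delta\to0$ and then as $\ell\to\infty$. The limit is the required $\Phi$.
\end{proof}

The slice $\Phi(x,\cdot)$ has a pole at $x$. Knowing the slice approximately therefore places $x$ near an analytic set. We use this to decide which local potential to take at $x$.

\begin{proposition}\label{glue}
Let $n$ be arbitrary, and suppose that there is $\Phi$ as in Proposition~\ref{diag}. Let $\sigma\geq0$ be a smooth $(1,1)$-form. Assume that for every proper analytic subset $Z$ there are $\chi\in C^\infty(X)$ and $c>0$ with $\alpha+dd^c\chi\geq c\sigma$ near $Z$. Then the class of $\alpha$ contains a current which dominates a positive multiple of $\sigma$.
\end{proposition}

\begin{proof}
Let $\mu$ be the probability measure proportional to $\omega^n$, and let $\|\cdot\|$ be the norm of $L^2(\mu)$. The set $\mathcal K$ of $\alpha$-psh functions with mean zero is compact in this norm. For almost every $x$ the mean $m(x)=\int\Phi(x,y)\,d\mu(y)$ is finite. Then $\varphi_x=\Phi(x,\cdot)-m(x)$ belongs to $\mathcal K$, and its Lelong number at $x$ is at least a fixed $\nu'>0$.

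For $\varphi\in\mathcal K$ let $Z_\varphi$ be the set where the Lelong number of $\varphi$ is at least $\nu'$. By Siu's theorem \cite{Si1} it is a proper analytic subset. Lelong numbers are upper semicontinuous jointly in the function and the point. Hence any neighbourhood of $Z_\varphi$ contains $Z_{\varphi'}$ for all $\varphi'\in\mathcal K$ close to $\varphi$.

Use the hypothesis for each $Z_\varphi$, pass to a finite cover of $\mathcal K$, and take a Lebesgue number and a finite net. We obtain $t,c>0$ and finitely many data $(p_i,W_i'\Subset W_i,\chi_i)$, with $p_i$ continuous of mean zero, $W_i',W_i$ open in $X$ and $\chi_i\in C^\infty(X)$, such that:
\begin{enumerate}
\item each $\varphi\in\mathcal K$ satisfies $\|\varphi-p_i\|<t$ for some $i$;
\item if $\varphi\in\mathcal K$ and $\|\varphi-p_i\|<2t$, then $Z_\varphi\subset W_i'$;
\item $\alpha+dd^c\chi_i\geq c\sigma$ on $W_i$.
\end{enumerate}

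Choose $M$ with $Mt^2>\max_i\|\chi_i\|_\infty$, and then $k>2M\max_i\|p_i\|_\infty$. The functions
\[
w_i(x)=\int_X\Phi(x,y)\big(k+2Mp_i(y)\big)\,d\mu(y)-M\|p_i\|^2
\]
are $k\alpha$-psh, because the density in brackets is positive and has integral $k$. For almost every $x$,
\[
w_i(x)=k\,m(x)+M\|\varphi_x\|^2-M\|\varphi_x-p_i\|^2.
\]

Put $w=\max_i(\chi_i+w_i)$. If the index $i$ attains the maximum at such a point $x$, then (1) and the choice of $M$ give $\|\varphi_x-p_i\|<2t$. By (2), $x\in Z_{\varphi_x}\subset W_i'$.

Every point of $X$ has a neighbourhood $W$ which, for each $i$, either lies in $W_i$ or misses $W_i'$. Almost everywhere on $W$, the function $w$ is thus the maximum over those $i$ for which $W\subset W_i$. By (3), $(k+1)\alpha+dd^cw\geq c\sigma$ on $W$. Dividing by $k+1$ completes the proof.
\end{proof}

The last ingredient is a standard gluing argument (compare \cite[Section 3]{DP}).

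\begin{lemma}\label{ext}
Let $S\subset Z\subset X$ be analytic sets with $Z\setminus S$ smooth, and suppose that $\alpha$ is K\"ahler near $S$. Let $u$ be a smooth function on $Z\setminus S$ which satisfies $\alpha+dd^cu>0$ there and tends to $-\infty$ at $S$. Then $\alpha$ is K\"ahler near $Z$.
\end{lemma}

\begin{proof}
Let $\alpha+dd^c\chi>0$ on the closure of a neighbourhood $W$ of $S$. For large $C$, the regularised maximum of $u$ and $\chi-C$ on $Z\cap W$ glues with $u$ outside $W$. The resulting function extends to some $f\in C^\infty(X)$ which equals $\chi-C$ near $S$. The form $\alpha+dd^cf$ is positive near $S$ and on the tangent spaces of $Z\setminus S$.

Let $q=\sum_{j,k}\zeta_j^2|f_{jk}|^2$, where $(\zeta_j)$ is a partition of unity and the $f_{jk}$ are local generators of the ideal of $Z$. At points of $Z$ the form $dd^cq$ is semipositive, and on $Z\setminus S$ its kernel is the tangent space. By compactness, $\alpha+dd^c(f+C'q)$ is positive at every point of $Z$ for large $C'$.
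\end{proof}

\begin{proof}[Proof of Theorem A]
Propositions~\ref{diag} and~\ref{glue}, with $\sigma=\omega$, give a K\"ahler current in the class of $\alpha$. By (R1) we may assume that its potential is smooth outside a proper analytic set $S$ and tends to $-\infty$ there. Apply Lemma~\ref{ext} with $Z=X$.
\end{proof}

\begin{proof}[Proof of Theorem B]
By Theorem A it is enough to show that $\alpha$ is K\"ahler near every analytic set $Z$ of dimension $d<n$. We use induction on $d$, the case $d=0$ being clear.

Let $\pi:\tilde Z\to X$ be a resolution of a $d$-dimensional component of $Z$, obtained by blowing up $X$ along smooth centres. The class of $\pi^*\alpha$ is nef and has positive top power. Since $d\leq3$, it has positive volume by Lemma~\ref{nef}.

Proper analytic subsets of $\tilde Z$ are mapped to sets of dimension less than $d$. So the induction hypothesis lets us apply Propositions~\ref{diag} and~\ref{glue} on $\tilde Z$ with $\sigma=\pi^*\omega$. We get a current dominating $c\,\pi^*\omega$ in the class of $\pi^*\alpha$. As $\pi$ comes from blow-ups, $\pi^*\omega+dd^c\varrho$ dominates a Hermitian metric for some quasi-psh function $\varrho$. Hence this class contains a K\"ahler current, which we regularise by (R1).

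Do this for each $d$-dimensional component. Let $S\subset Z$ be an analytic set of dimension less than $d$ which contains the singular locus, the components of lower dimension, the images of the poles, and the loci over which the resolutions are not isomorphisms. Add to each potential a small multiple of a quasi-psh function which has logarithmic poles along $\pi^{-1}(S)$ and is smooth elsewhere. These potentials define a function $u$ on $Z\setminus S$ to which Lemma~\ref{ext} applies.
\end{proof}

\section{the Demailly--P\u aun conjecture on pluriclosed fourfolds}

When $dd^c\omega=0$, the mixed mass $\int\beta^3\wedge\omega$ of a smooth closed form $\beta$ depends only on its class. Our forms are defined only on an open subset and are not closed. We bound their mixed masses by comparison with an envelope for the complex Hessian equation.

\begin{proof}[Proof of Theorem C]
By Lemma~\ref{nef} we may assume that $\alpha$ has positive volume. We use the notation of Section~\ref{S3}. Let $G$ be as in (R3), and put $\tau=\int\alpha\wedge G/\int\omega\wedge G\geq0$. We shall bound $\tau$ from below independently of $G$.

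Since $dd^cG=0$, the linear elliptic equation
\[
(\alpha+dd^c\varphi)\wedge G=\tau\,\omega\wedge G
\]
has a smooth solution, which we normalise so that $-\Lambda\leq\varphi\leq0$. Apply Lemma~\ref{one} with $b=2L_0$. Then $\{v>-L_0\}\subset R_b$.

Almost everywhere on $E$ we have $\theta_h\wedge G=(\tau+B\delta)\,\omega\wedge G$. So the least eigenvalue of $\theta_h$ with respect to $\omega$ is at most $\tau+B\delta$ there. Consequently $\theta_h^4\leq4(\tau+B\delta)\,\theta_h^3\wedge\omega$ on $E$. Together with \eqref{mass} and Lemma~\ref{one} this gives
\begin{equation}\label{tau}
c_0\leq64(\tau+B\delta)\int_E\theta_h^3\wedge\omega+o(1).
\end{equation}

To estimate the integral, set $a=b+2+\Lambda$ and $b'=2a+b/2+4$. Let $h'$ be the $\overline\Gamma_3$-envelope of $\vartheta_{b'}(-v)$ with respect to $\hat\theta$, and put $\theta_1=\hat\theta+dd^ch'$. Then $0\leq h'\leq-v$. By (R2), almost everywhere on $U\cap\{h'<b'\}$ either $\theta_1^3\wedge\omega=0$ or $\theta_1=\alpha+B\delta\omega$. Thus
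\begin{equation}\label{hess}
\theta_1^3\wedge\omega\leq(A+B)^3\omega^4\quad\text{on }U\cap\{h'<b'\}.
\end{equation}

Put
\[
\theta_0=\frac{\theta_h+\theta'}2,\qquad\rho=\frac{h+\delta v}2-h'+2a+1,
\]
so that $\theta_0=\theta_1+dd^c\rho$ on $U$. On $E$ we have $-v=h-\varphi\leq a$, and hence $\rho\geq1$. On $\{\rho\geq0\}$ we have $h'-\delta v/2\leq b'-1$. So this set is compact in $U\cap\{h'<b'\}$. Also $\rho\leq b'$.

Let $P=\theta_0^2+\theta_0\wedge\theta_1+\theta_1^2$. G\aa rding's inequality gives $d\rho\wedge d^c\rho\wedge P\wedge\omega\geq0$. Therefore, as in \eqref{parts},
\begin{equation}\label{last}
\int\chi_0(\rho)(\theta_0^3-\theta_1^3)\wedge\omega\leq\int\chi_1(\rho)\,dd^c(P\wedge\omega).
\end{equation}
On $U$ we have $d\theta_i=B\delta\,d\omega$ and $dd^c\theta_i=dd^c\omega=0$. Hence
\[
dd^c(\theta_i\wedge\theta_j\wedge\omega)=2B\delta\,d\omega\wedge d^c\omega\wedge(\theta_i+\theta_j+B\delta\omega).
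\]
The norm of a form in $\overline\Gamma_2$ is bounded by a multiple of its trace. By \eqref{trace}, the traces of $\theta_h$, $\theta'$ and $\theta_1$ have uniformly bounded integrals. So the right hand side of \eqref{last} is $O(\delta)$. Using \eqref{hess} and $\theta_h\leq2\theta_0$, we conclude that
\[
\int_E\theta_h^3\wedge\omega\leq M+o(1),\qquad M=8(A+B)^3\int_X\omega^4.
\]

The error terms depend on $G$, but $c_0$ and $M$ do not. Letting $\delta\to0$ in \eqref{tau} yields $\tau\geq c_0/(64M)$. By (R3), the class of $\alpha$ contains a current dominating $c_0\,\omega/(64M)$. Thus $X$ is bimeromorphic to a K\"ahler manifold \cite{DP}. Such a manifold is K\"ahler if it has a pluriclosed metric, by a theorem of Chiose \cite{Ch1}.
\end{proof}

\end{document}
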